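\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bA}{{\mathbb A}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\calW}{{\mathcal W}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\calZ}{{\mathcal Z}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Spin}{Spin}

\begin{document}

\title{Symmetric Compositions and the Rationality Problem for $F_4$}
\author{Claude}
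\date{Autonomous unpublished manuscript}

\begin{abstract}
Every algebraic group of type $F_4$ over a field of characteristic
$\ne 2,3$ is shown to be stably rational: its product with the affine
space of dimension $22$ is a rational variety. As a consequence, these
groups are $R$-trivial and satisfy weak approximation. The simply
connected trialitarian groups with trivial Tits algebras are stably
rational too. The proof rests on the description of the Albert algebra
by three copies of a symmetric composition algebra, in which the
orthogonality of idempotents becomes a system of linear equations.
\end{abstract}

\maketitle

\section{Introduction}

A semisimple algebraic group is a unirational variety over its field of
definition, and it is rational if it is split. Deciding which nonsplit
groups are rational, or at least stably rational, is a classical
problem, closely tied to weak approximation and to the structure of the
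group of rational points.

Groups of rank at most $2$ are rational (see \cite{V}), and this settles
type $G_2$. Platonov found simply connected groups of type $A_n$ which
are not rational, and Merkurjev \cite{Me2} found adjoint classical groups
which are not. Chernousov and Platonov \cite{CP} proved the rationality
of many exceptional groups, while Gille \cite{Gi2} constructed
nonrational simply connected groups of several exceptional types,
including ${}^3D_4$ and $E_8$.

For type $F_4$ the problem has stayed open. These are the automorphism
groups of the Albert algebras. Reduced Albert algebras can be handled by
means of Pfister forms, so the difficulty lies with the division
algebras. Alsaody, Chernousov and Pianzola \cite{ACP1}, and independently
Thakur \cite{T3}, proved that the structure group of any Albert algebra
is $R$-trivial. The automorphism group has been shown to be $R$-trivial
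for the first Tits constructions and, more generally, for the Albert
algebras all of whose isotopes are isomorphic \cite{ACP2,T2}. For an
arbitrary Albert division algebra even this weak form of rationality was
unknown.

Here a variety $X$ over $F$ is \emph{stably rational} if $X\times\bA^n$
is rational for some $n$. A connected group $G$ is \emph{$R$-trivial} if,
for any field $E\supseteq F$ and any $g\in G(E)$, some rational map
$\bA^1_E\dashrightarrow G_E$ takes $0$ to $1$ and $1$ to $g$. Stably
rational groups are $R$-trivial \cite[Proposition~1]{Me2}. Birational
equivalence over $F$ will be denoted by $\sim$.

\emph{Throughout the paper, the characteristic of the ground field $F$ is
different from $2$ and $3$.} Over a finite field the groups considered
here are quasi-split, hence rational, so $F$ will be taken to be
infinite.

Our tool is the notion of \emph{symmetric composition algebra}. This is
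an algebra $(S,*)$ with a nondegenerate multiplicative quadratic form $q$
such that
\begin{equation}\label{eq:sym}
q(x*y,z)=q(x,y*z),\qquad (x*y)*x=x*(y*x)=q(x)y,
\end{equation}
where $q(x,y)=q(x+y)-q(x)-q(y)$ (see \cite[Ch.~VIII]{KMRT}). In
\cite{E}, Elduque obtains his models of the exceptional Lie algebras from
three copies of a tensor product of such algebras, multiplied by a single
rule which is invariant under the cyclic permutation of the copies.
Triality is thus turned into a visible symmetry of the formulas, as it is
in the model \eqref{eq:model} of the Albert algebra.

\bigskip

The aim of this paper is to prove (Theorem \ref{th:main}) that
\begin{center}
\emph{$G\times\bA^{22}$ is a rational variety for any group $G$ of type
$F_4$ over $F$.}
\end{center}

Section 2 recalls the relevant facts on Albert algebras. In Section 3 the
variety of embeddings of a cubic \'etale algebra $L$ in an Albert algebra
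$J$ will be parametrized by solving a cyclic system of linear equations.
Section 4 will determine which embeddings are conjugate. It will follow
that $\Aut(J)$ is stably birational to the subgroup of type $D_4$ which
fixes $L$, for \emph{any} $L$. Finally, in Section 5 the cyclic
permutation of the three copies will be used to show that this subgroup
is stably rational if $L$ is cyclic, and the main result will be deduced.

\section{Albert algebras and symmetric compositions}

Let $F_s$ be a separable closure of $F$ and let $(S,*,q)$ be the split
para-octonion algebra over $F_s$, so that $x*y=\bar x\bar y$ in terms of
the octonion product. Indices are taken modulo $3$. The split Albert
algebra is the space $F_s^3\oplus S^3$, with unity $(1,1,1;0,0,0)$, in
which the norm, trace form and adjoint of elements $X=(\xi_i;x_i)$ and
$Y=(\zeta_i;y_i)$ are given by (see \cite[\S 38]{KMRT}):
\begin{equation}\label{eq:model}
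\left\{
\begin{aligned}
&N(X)=\xi_1\xi_2\xi_3-\textstyle\sum_i\xi_iq(x_i)+q(x_1,x_2*x_3),\\
&T(X,Y)=\textstyle\sum_i\xi_i\zeta_i+\sum_iq(x_i,y_i),\\
&X^\#=\bigl(\xi_{i+1}\xi_{i+2}-q(x_i)\,;\,
       x_{i+1}*x_{i+2}-\xi_ix_i\bigr).
\end{aligned}\right.
\end{equation}
The derivative of $N$ at $X$ along $Y$ is $T(X^\#,Y)$. The linearization
of the adjoint is written $X\times Y$. The canonical basis
$(c_1,c_2,c_3)$ of $F_s^3$ is a \emph{frame}, that is, a triple of
orthogonal primitive idempotents. Any frame is conjugate to this one.

From now on, $J$ will be an Albert algebra over $F$ and $L$ a cubic
\'etale subalgebra of $J$. The letter $E$ will always denote a field
containing $F$, and $L_E=L\otimes E$. Consider the algebraic groups
\[
H\subseteq G\subseteq I,
\]
where $I$ is the group of isometries of $N$, $G=\Aut(J)$ is the
stabilizer of $1$ in $I$, and $H$ is the pointwise stabilizer of $L$.
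They are simply connected of types $E_6$, $F_4$ and $D_4$ respectively
(see \cite{KMRT,SV}).

Identify $J\otimes F_s$ with the model \eqref{eq:model} in such a way
that the $c_i$'s span $L\otimes F_s$. The orthogonal complement $V$ of
$L$ then becomes $S^3$. It is an $L$-module by means of $av=-a\times v$,
and it carries the quadratic form $Q:V\rightarrow L$ such that $-Q(v)$ is
the component of $v^\#$ in $L$. In coordinates, $c_i$ is the projection
on the $i^{\text{th}}$ copy of $S$ and $Q(v)=\sum_iq(x_i)c_i$. For
$a\in L$ and $v\in V$,
\begin{equation}\label{eq:springer}
N(a+v)=N(a)-\Tr\bigl(aQ(v)\bigr)+N(v).
\end{equation}
The elements of $V$ are the directions along which the derivative of $N$
vanishes at all points of $L$. Hence any element of $I$ which preserves
$L$ preserves $V$ too.

\bigskip

Any primitive idempotent $c$ of $J_E$ gives a Peirce decomposition
\[
J_E=Ec\oplus W(c)\oplus P(c),
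\]
with summands of dimensions $1$, $16$ and $10$. For $c=c_1$, the
coordinates on $W(c)$ are $(x_2,x_3)$, and those on $P(c)$ are
$(\xi_2,\xi_3,x_1)$. For $y\in P(c)$ one has $y^\#=n_c(y)c$, with
$n_c=\xi_2\xi_3-q(x_1)$. For $z\in W(c)$, denote by $h(z)$ the component
of $z^2$ in $P(c)$:
\begin{equation}\label{eq:h}
h(x_2,x_3)=\bigl(q(x_3),\,q(x_2),\,x_2*x_3\bigr).
\end{equation}
Then $n_c\circ h=0$. Besides, \eqref{eq:model} shows that for $m\in E$,
$z\in W(c)$ and $u\in P(c)$,
\begin{equation}\label{eq:rank1}
(mc+z+u)^\#=0\quad\text{implies}\quad h(z)=mu\ \text{ and }\ n_c(u)=0.
\end{equation}

By a result of Serre and Rost (see \cite[\S 40]{KMRT}), there is a
$3$-fold Pfister form $\pi$, on an eight dimensional space $C$ over $F$,
such that $\pi_E$ is the norm of the coordinate octonion algebra of $J_E$
whenever $J_E$ is reduced. In this case any primitive idempotent $c$
belongs to a frame, and the quadratic forms on the three off-diagonal
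Peirce spaces of any frame are similar to $\pi_E$ \cite[Ch.~5]{SV}. So
$n_c$ is the sum of a hyperbolic plane and a form similar to $\pi_E$. The
similarity factors of a Pfister form are its nonzero values. Therefore,
for $\lambda\in E^\times$,
\begin{equation}\label{eq:round}
\lambda n_c\cong n_c\quad\text{if and only if}\quad
\text{$\lambda$ is a value of $\pi_E$.}
\end{equation}

Let $D(E)$ be the set of invertible values of $\pi$ on $C\otimes L_E$. It
is a subgroup of $L_E^\times$ which contains the squares. For
$\lambda\in L_E^\times$, consider the variety over $E$
\[
\calW_\lambda=\{y\in C\otimes L_E:\ \lambda\pi(y)\in\bG_m\},
\]
where $\bG_m$ stands for the invertible scalars in $L_E$.

\begin{lemma}\label{le:W}
The variety $\calW_\lambda$ is smooth and geometrically integral of
dimension $22$. It has a rational point if and only if
$\lambda\in E^\times D(E)$, and then it is rational.
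\end{lemma}
\begin{proof}
Over an algebraic closure, $\calW_\lambda$ is smooth over $\bG_m$, and
the fibers are products of three affine quadrics of dimension $7$. This
gives the first assertion, and the criterion for a rational point is
clear.

If $\lambda\in E^\times D(E)$, then $\calW_\lambda\cong\calW_1$. Take a
basis $\{1,\theta,\theta'\}$ of $L$ and write
$y=y_0+\theta y_1+\theta'y_2$, with $y_i\in C$. As $\pi$ is defined over
$F$,
\[
\pi(y)=\pi(y_0)+\theta\pi(y_0,y_1)+\theta'\pi(y_0,y_2)
       +\pi(\theta y_1+\theta'y_2).
\]
So the vanishing of the coefficients of $\theta$ and $\theta'$ amounts to
two equations of degree one in $y_0$, which are independent if $y_1$ and
$y_2$ are. The solutions with $y_1,y_2$ independent form a rational
variety of dimension $22$. This variety meets $\calW_1$ in a nonempty
open set, since the locus $\pi(y)=0$ has dimension $21$.
\end{proof}

The following simple device will be used twice.

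\begin{lemma}\label{le:swap}
Let $X\rightarrow B$ and $Y\rightarrow B$ be dominant morphisms of
integral varieties, with geometrically integral generic fibers $X_b$ and
$Y_b$. Let $X'$ and $Y'$ be geometrically integral varieties over $F$.
Assume that $X_b$ becomes birational to $X'$ over $F(Y)$, and that $Y_b$
becomes birational to $Y'$ over $F(X)$. Then $X\times Y'\sim Y\times X'$.
\end{lemma}
\begin{proof}
Both function fields are isomorphic to that of $X_b\times_{F(B)}Y_b$.
\end{proof}

\section{The variety of frames}

Let $\calX=G/H$ be the variety of embeddings $\iota:L\rightarrow J$, and
let $\iota_0$ be the inclusion. Then $\calX$ is smooth and geometrically
irreducible of dimension $24$. Over $F_s$ it is the variety of frames
$(c_1',c_2',c_3')$.

Let $c\in L\otimes L\subseteq J\otimes L$ be the separability idempotent,
so that $(a\otimes 1)c=(1\otimes a)c$ for any $a\in L$. Its images under
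the three homomorphisms $L\rightarrow F_s$ are $c_1$, $c_2$ and $c_3$.
The constructions in Section 2 apply to $c$ over each of the fields of
which $L$ is the product. They give $L$-modules $W=W(c)$ and $P=P(c)$,
which will be regarded as affine spaces over $F$. Thus
\[
W\otimes_FF_s=\textstyle\prod_iW(c_i),\qquad
P\otimes_FF_s=\prod_iP(c_i),
\]
and the Galois group permutes the factors as it permutes the $c_i$'s. For
$\iota\in\calX(E)$, write
\[
(\iota\otimes 1)(c)=m(\iota)c+z(\iota)+u(\iota),
\]
with $m(\iota)\in L_E$, $z(\iota)\in W_E$ and $u(\iota)\in P_E$.

Let $\calQ$ be the Weil restriction from $L$ to $F$ of the projective
quadric $n_c=0$ in $\bP(P)$. By \eqref{eq:rank1} there is a rational map,
defined over $F$,
\[
\rho:\calX\dashrightarrow\calQ,\qquad \iota\mapsto[u(\iota)].
\]

To study it, let us work over an algebraic closure. By \eqref{eq:sym} and
\eqref{eq:model}, the elements $X$ with $X^\#=0$ and $\xi_{i+2}=1$ are
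the elements $X_i(\alpha,\beta)$, for $\alpha,\beta\in S$, with
coordinates
\[
\begin{aligned}
\xi_i&=q(\beta),&\xi_{i+1}&=q(\alpha),&\xi_{i+2}&=1,\\
x_i&=\alpha,&x_{i+1}&=\beta,&x_{i+2}&=\alpha*\beta.
\end{aligned}
\]
The trilinear form $q(x,y*z)$ is invariant under cyclic permutations.
Hence
\begin{equation}\label{eq:key}
\begin{split}
T\bigl(X_i(\alpha,\beta)&,X_{i+1}(\alpha',\beta')\bigr)\\
&=q(\beta)+q(\alpha)q(\beta')+q(\alpha')\\
&\qquad+q(\alpha,\alpha'*\beta')+q(\beta,\alpha')
       +q(\alpha*\beta,\beta')\\
&=q(\beta+\beta'*\alpha+\alpha').
\end{split}
\end{equation}

\begin{proposition}\label{pr:frames}
The map $\rho$ is birational.
\end{proposition}
\begin{proof}
This may be checked over an algebraic closure. Consider the open set of
the frames with $T(c_i',c_{i+2})\ne 0$ for all $i$. There $c_i'$ is a
nonzero multiple of some $X_i=X_i(\alpha_i,\beta_i)$. The component of
$X_i$ in $P(c_i)$ is $(q(\alpha_i),1,\alpha_i)$, so
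$(\alpha_1,\alpha_2,\alpha_3)$ are affine coordinates of $\rho(\iota)$ in
$\calQ$.

Let $Y$ be tangent to the cone $X^\#=0$ at $X_{i+1}$. Then
$c_{i+1}'\times Y=0$, so $Y$ has no component in $P(c_{i+1}')$. Since
$c_i'\in P(c_{i+1}')$, we get $T(X_i,Y)=0$. Differentiating
\eqref{eq:key} with respect to $\alpha'$, it follows that
\begin{equation}\label{eq:linear}
\beta_i+\beta_{i+1}*\alpha_i+\alpha_{i+1}=0\qquad(i=1,2,3).
\end{equation}
This is a square system of linear equations for the $\beta_i$'s. At the
frame $(c_3,c_1,c_2)$ all the $\alpha_i$'s vanish, and the matrix of the
system is the identity. Therefore, on a dense open subset of $\calX$, the
$\beta_i$'s and the idempotents $c_i'=X_i/T(X_i,1)$ are rational
functions of the $\alpha_i$'s. So the $24$ coordinates of the
$\alpha_i$'s generate the function field of $\calX$, which has
transcendence degree $24$.
\end{proof}

\begin{remark}
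If $S$ is replaced by the ground field, the variety of frames is open in
an intersection of three divisors in $\bP^2\times\bP^2\times\bP^2$.
Kuznetsov and Prokhorov \cite{KP} proved that the twisted forms of this
threefold with a rational point are rational. The idea of projecting each
factor from a base point is taken from their work.
\end{remark}

\bigskip

An element $u=(u_1,u_2,u_3)$ of $P\otimes_FF_s$ will be said to be
\emph{balanced} if
\[
T(u_i,c_{i+1})-T(u_{i+1},c_i)\quad\text{does not depend on $i$.}
\]
These are two linear conditions, and the subspace they define is stable
under the Galois group, hence defined over $F$. For any frame, all the
rows and columns of the matrix $\bigl(T(c_i',c_j)\bigr)$ add up to $1$.
This shows that $u(\iota)$ is balanced for any $\iota$. Consider now
\[
\calZ=\{z\in W:\ h(z)\text{ is balanced}\}.
\]

\begin{proposition}\label{pr:Z}
$\calZ$ is geometrically irreducible, and it is rational over $F$ of
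dimension $46$.
\end{proposition}
\begin{proof}
An element of $W\otimes_FF_s$ is a family $(z_{ij})_{i\ne j}$. Here
$z_{ij}$ is the component of $z_i\in W(c_i)$ in the $k^{\text{th}}$ copy
of $S$, for $\{i,j,k\}=\{1,2,3\}$. By \eqref{eq:h},
$T(h(z_i),c_j)=q(z_{ij})$. So $\calZ$ is defined by $f_1=f_2=f_3$, where
\[
f_i=q(z_{i,i+1})-q(z_{i+1,i}).
\]
The $f_i$'s are nondegenerate forms on three disjoint sets of $16$
variables. Thus all the fibers of $f_1:\calZ\rightarrow\bA^1$ are
geometrically irreducible of dimension $45$. Each component of $\calZ$
has dimension at least $46$, so it dominates $\bA^1$. Hence there is only
one.

Let $\delta\in F_s^\times$ be a square root of the discriminant of $L$.
The Galois group acts on $\delta$ through the sign of its action on the
$c_i$'s. Therefore the formulas
\[
v=\sum_i(z_{i,i+1}+z_{i+1,i}),\qquad
v'=\delta^{-1}\sum_i(z_{i,i+1}-z_{i+1,i})
\]
give an isomorphism $W\cong V\oplus V$ defined over $F$. The polar form
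of $Q$ satisfies $Q(v,v')=2\delta^{-1}\sum_if_ic_{i+2}$, so
\[
\calZ\cong\{(v,v')\in V\oplus V:\ Q(v,v')\text{ is a scalar}\}.
\]
Over the open subset of $V$ where $Q(v)$ is invertible, this is a vector
bundle of rank $22$.
\end{proof}

Choose a dense open subset $\calX^\circ$ of $\calX$, defined over $F$, on
which:
\begin{itemize}
\item $\rho$ is an open immersion;
\item $m(\iota)$ and $1-m(\iota)$ are invertible;
\item the linear system in $\lambda\in L$ which expresses that
$\lambda u(\iota)$ is balanced has rank $2$, so its solutions are the
scalars.
\end{itemize}
This is possible because $m(\iota_0)=1$, while at the frame
$(c_3,c_1,c_2)$ one has $m=0$ and the linear system reads
$\lambda_1=\lambda_2=\lambda_3$.

Let $\calZ^\circ$ be the open subset of $\calZ$ where $[h(z)]$ is defined
and belongs to $\rho(\calX^\circ)$, and let
\[
\eta:\calZ^\circ\longrightarrow\calX^\circ,\qquad
z\mapsto\rho^{-1}[h(z)].
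\]

\begin{proposition}\label{pr:fiber}
The fiber of $\eta$ over any $\iota\in\calX^\circ(E)$ is isomorphic to
$\calW_{m(\iota)}$. In particular, $\eta$ is surjective and
$\calZ^\circ$ is dense in $\calZ$.
\end{proposition}
\begin{proof}
Write $m=m(\iota)$ and $u=u(\iota)$. The computations below are valid for
points with values in any $E$-algebra. The fiber consists of the elements
$z\in W$ with $h(z)=\lambda u$, where $\lambda$ is invertible in $L$ and
$\lambda u$ is balanced. By the choice of $\calX^\circ$, this means that
$h(z)\in\bG_mu$.

We have $u^\#=0$ and $T(u,1)=1-m$. So $e=u/(1-m)$ is a primitive
idempotent of $J\otimes L_E$, orthogonal to $c$. Let $W'\subseteq W_E$ be
the Peirce space of the pair $(c,e)$, and let $q'$ be its quadratic form,
which is similar to $\pi$. For an invertible $\lambda$,
\[
h(z)=\lambda u\quad\text{if and only if}\quad
z\in W'\ \text{ and }\ q'(z)=\lambda(1-m).
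\]
Indeed, after extending scalars we may take $c=c_1$ and $e=c_2$. In
\eqref{eq:h}, if $q(x_3)$ is invertible, then $x_2*x_3=0$ forces $x_2=0$
by \eqref{eq:sym}.

Now $h(z(\iota))=mu$ by \eqref{eq:rank1}. Hence the form $q'/(1-m)$ takes
the value $m$, so it is isometric to $m\pi$, and the result follows.
\end{proof}

\section{Multipliers and conjugate embeddings}

Let $\bT$ be the torus of the elements of norm $1$ in $L$. Let $\Sigma$
be the subgroup of the elements $s\in I$ which act on $L$ as the
multiplication by some $\mu(s)\in\bT$, the \emph{multiplier} of $s$. By
\eqref{eq:springer},
\[
Q(sv)=\mu(s)^{-1}Q(v),\qquad N(sv)=N(v),
\]
for any $v\in V$. Any $t\in\bT$ gives the element
$a+v\mapsto t^{-2}a+tv$ of $\Sigma$, which commutes with $H$. Thus there
is an exact sequence
\[
1\longrightarrow H\longrightarrow\Sigma
\overset{\mu}{\longrightarrow}\bT\longrightarrow 1,
\]
and $\Sigma$ is smooth and connected of dimension $30$.

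The $2$-torsion subgroup $Z$ of $\bT$ is the center of $H$. The group
$H^1(E,Z)$ is the kernel of the norm map
$L_E^\times/L_E^{\times 2}\rightarrow E^\times/E^{\times 2}$. The fiber
of $\mu$ over $w\in\bT(E)$ is the $H$-torsor induced by the square class
of $w$. So $w$ belongs to $\mu(\Sigma(E))$ if and only if this class lies
in the kernel of $H^1(E,Z)\rightarrow H^1(E,H)$. This kernel is a
subgroup, being the image of $(H/Z)(E)$.

Two known results will be needed.

\begin{itemize}
\item \emph{The weak Skolem--Noether theorem} of Garibaldi and Petersson
\cite{GP} (see also \cite{ACP1}). For any $\iota\in\calX(E)$ there are an
element $w\in L_E^\times$ and a norm similarity $\varphi$ of $J_E$ such
that
\begin{equation}\label{eq:SN}
\varphi(a)=\iota(wa)\qquad\text{for any $a\in L_E$.}
\end{equation}

\item \emph{Gille's norm principle} \cite{Gi1} (see also
\cite[\S 2]{ACP1}). Let $M/E$ be a finite separable extension. Take a
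class in the kernel of $H^1(M(t),Z)\rightarrow H^1(M(t),H)$ which is
defined at $t=0$ and $t=1$, and is trivial at $t=0$. Then the
corestriction of its value at $t=1$ lies in the kernel of
$H^1(E,Z)\rightarrow H^1(E,H)$.
\end{itemize}

In \eqref{eq:SN} one may compose $\varphi$ with the norm similarity
$N(w)U_{w^{-2}}$, which replaces $w$ by $N(w)w^{-3}$. Hence it may be
assumed that $w\in\bT(E)$ and $\varphi\in I(E)$.

\begin{lemma}\label{le:wm}
Let $\iota\in\calX(E)$, with $m(\iota)$ invertible. If $\varphi\in I(E)$
and $w\in\bT(E)$ satisfy \eqref{eq:SN}, then $w\,m(\iota)\in D(E)$.
\end{lemma}
\begin{proof}
We work over each of the fields of which $L_E$ is the product. Put
$c'=(\iota\otimes 1)(c)$ and $m=m(\iota)=T(c,c')$. For any $X$, consider
the quadratic form $f_X(Y)=T(X,Y^\#)$ on $J$. If $X$ is a primitive
idempotent, then $f_X$ has rank $10$ and its nondegenerate part is $n_X$.
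For $Y\in P(c)$ we have $Y^\#=n_c(Y)c$, so $f_{c'}(Y)=m\,n_c(Y)$. Hence
$n_{c'}\cong m\,n_c$.

On the other hand, $f_X(Y)$ is a derivative of $N$, so
$f_{\varphi X}(\varphi Y)=f_X(Y)$. As $\varphi(c)=wc'$, we get
$n_c\cong w\,n_{c'}\cong wm\,n_c$, and \eqref{eq:round} applies.
\end{proof}

\begin{proposition}\label{pr:mult}
$\mu(\Sigma(E))=\bT(E)\cap D(E)=\bT(E)\cap E^\times D(E)$.
\end{proposition}
\begin{proof}
Lemma \ref{le:wm} with $\iota=\iota_0$ gives
$\mu(\Sigma(E))\subseteq D(E)$. Conversely, let $w=k\lambda\in\bT(E)$,
with $k\in E^\times$ and $\lambda\in D(E)$. Then
$w^{-1}=w^\#=k^2\lambda^\#$. So it is enough to prove that the class of
$\lambda^\#=N(\lambda)/\lambda$ in $H^1(E,Z)$ becomes trivial in
$H^1(E,H)$.

By multiplicativity, we may assume that $\lambda$ is $1$ in all but one
of the factors of $L_E$, say $L'$. Its component in $L'$ is the norm of
an octonion. Hence it equals $N_{M/L'}(e)$ for some $e\in M^\times$,
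where $M/L'$ is an extension of degree at most $2$ which splits $\pi$.
The homomorphism $L\rightarrow L'\rightarrow M$ gives a decomposition
$L_M=M\times M'$, with $M'$ quadratic \'etale over $M$. The norm from
$L_M$ to $L_E$ takes $(e,1)$ to $\lambda$, and it takes $(e,1)^\#=(1,e)$
to $\lambda^\#$. So $\lambda^\#$ is the corestriction of the class
$(1,e)\in H^1(M,Z)$.

Let $c_1$ be the unity of the factor $M$ of $L_M$, and let $q_1$ be the
corresponding component of $Q$. The form $n_{c_1}$ is hyperbolic, because
$\pi_M$ is. It is the orthogonal sum of the norm form of $M'$ and $-q_1$.
Hence $q_1$ has Witt index at least $3$, and $H_M\cong\Spin(q_1)$ is
quasi-split. So $Z_M$ lies in a quasi-trivial maximal torus of $H_M$, and
the map $H^1(M(t),Z)\rightarrow H^1(M(t),H)$ is trivial. Now apply the
norm principle to the class $\bigl(1,1+t(e-1)\bigr)$.
\end{proof}

\begin{corollary}\label{co:conj}
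Let $\iota\in\calX(E)$, with $m(\iota)$ invertible. Then
$\iota\in G(E)\iota_0$ if and only if $m(\iota)\in E^\times D(E)$.
\end{corollary}
\begin{proof}
If $\iota=g\iota_0$, use Lemma \ref{le:wm} with $\varphi=g$ and $w=1$.
Conversely, assume that $m(\iota)\in E^\times D(E)$, and take
$\varphi\in I(E)$ and $w\in\bT(E)$ as in \eqref{eq:SN}. Then
$w\in E^\times D(E)$ by Lemma \ref{le:wm}, so $w=\mu(s)$ for some
$s\in\Sigma(E)$. The isometry $\varphi s^{-1}$ restricts to $\iota$ on
$L$. In particular it fixes $1$, so it belongs to $G(E)$.
\end{proof}

The next result puts together the last two sections.

\begin{theorem}\label{th:GH}
For any cubic \'etale subalgebra $L$ of any Albert algebra $J$,
\[
G\times\bA^{22}\sim H\times\bA^{46}.
\]
\end{theorem}
\begin{proof}
Apply Lemma \ref{le:swap} to $G\rightarrow\calX$, $g\mapsto g\iota_0$,
and to $\eta:\calZ^\circ\rightarrow\calX$. Let $\iota$ be the generic
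point of $\calX$. The generic fibers are an $H$-torsor and, by
Proposition \ref{pr:fiber}, the variety $\calW_{m(\iota)}$. By Corollary
\ref{co:conj} and Lemma \ref{le:W}, they have rational points over the
same fields. Hence the first one becomes isomorphic to $H$ over
$F(\calZ)$, and the second one becomes rational of dimension $22$ over
$F(G)$. Thus $G\times\bA^{22}\sim\calZ\times H$, and Proposition
\ref{pr:Z} finishes the proof.
\end{proof}

\section{Stable rationality}

\subsection{$\mathbf{D_4}$}\quad\null

In this subsection $L$ is assumed to be \emph{cyclic}: either
$F\times F\times F$ or a cyclic cubic field extension of $F$. Let
$\sigma$ be an automorphism of order $3$ of $L$, and number the
idempotents so that $\sigma(c_i)=c_{i+1}$.

\begin{proposition}\label{pr:HS}
$H\times\bA^{24}\sim\Sigma\times\bA^{22}$.
\end{proposition}
\begin{proof}
Let $Y$ be the open subset of $C\otimes L$ where $\pi$ is invertible.
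Apply Lemma \ref{le:swap} to $\mu:\Sigma\rightarrow\bT$ and to the map
$Y\rightarrow\bT$, $y\mapsto\sigma(\pi(y))/\pi(y)$. By Hilbert's Theorem
90, any $w\in\bT(E)$ can be written as $\lambda/\sigma(\lambda)$. The
fiber of $Y$ over $w$ is then $\calW_\lambda$.

The group $D(E)$ is stable under $\sigma$, and
$w\sigma(\lambda)^2=N(\lambda)/\sigma^2(\lambda)$. It follows that
$w\in E^\times D(E)$ if and only if $\lambda\in E^\times D(E)$. By
Proposition \ref{pr:mult} and Lemma \ref{le:W}, the two generic fibers
have rational points over the same fields. Over these fields the first
one is isomorphic to $H$, and the second one is rational.
\end{proof}

The following fact on the Rost invariant (see \cite{GMS}) is known, but a
short proof is included for completeness.

\begin{lemma}\label{le:A2}
Let $A$ be a simply connected group of type $A_2$ over $E$. Then the Rost
invariant has trivial kernel on $H^1(E,A)$.
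\end{lemma}
\begin{proof}
For inner forms this is a theorem of Merkurjev and Suslin
\cite[12.2]{MS}. So let $A=\SU(B,\tau)$, where $B$ has degree $3$ over a
quadratic field extension $K$ of $E$. By \cite[\S 29]{KMRT}, a class in
$H^1(E,A)$ is given by a pair $(u,z)$, with $u=\tau(u)\in B^\times$,
$z\in K^\times$ and $\Nrd(u)=z\bar z$. The pairs $(u,z)$ and
$(bu\tau(b),\Nrd(b)z)$, for $b\in B^\times$, give the same class. Assume
that the Rost invariant vanishes. The inner case, over $K$, shows that
$z\in\Nrd(B^\times)$.

Over an extension of odd degree of $E$ which splits $B$, the elements $1$
and $u$ correspond to two hermitian forms of rank $3$. The Rost invariant
is the Arason invariant of the difference of their trace forms
\cite[\S 31]{KMRT}. This difference has dimension $12<16$, so it is
hyperbolic, and the hermitian forms are isometric. By \cite{BL},
isometry of hermitian forms descends along extensions of odd degree. So
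we may take $u=1$, and then $z\in\Nrd(B^\times)$ and $z\bar z=1$.

It remains to see that $z$ is the reduced norm of a unitary element of
$B$. These reduced norms are the quotients $y/\bar y$ with
$y\in\Nrd(B^\times)$ \cite[Proposition~6.1]{Me1}, so $z^2=z/\bar z$ is
one of them. So is $z^3=\Nrd(z)$, and hence $z$ too.
\end{proof}

Let $V^\circ$ be the open subset of $V$ given by
\[
N(Q(v))\ne 0,\qquad N(v)^2\ne 4N(Q(v)).
\]
Its orbits over an algebraically closed field are easy to describe.
Acting with $L^\times$, which commutes with $H$, one may assume that
$q(x_i)=1$ for all $i$. The group $H=\Spin_8$ moves $x_1$ to $1$, with
stabilizer $\Spin_7$, and this group moves $x_2$ to $1$, with stabilizer
$G_2=\Aut(S)$. Then $N(v)$ is the trace of the octonion $x_3$. The group
$G_2$ is transitive on the octonions with norm $1$ and a given trace
$\ne\pm2$, with stabilizer $\SL_3$ (see \cite[Ch.~2 and 3]{SV}).
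Therefore:
\begin{itemize}
\item two elements of $V^\circ$ are conjugate under $H$ if and only if
$Q$ and $N$ agree on them;
\item they are conjugate under $\Sigma$ if and only if $N\circ Q$ and $N$
agree on them;
\item the stabilizer $A_v$ of $v\in V^\circ$ is the same in $\Sigma$ as
in $H$, and it is simply connected of type $A_2$.
\end{itemize}
As a module for $\SL_3$, the algebra $J$ is the sum of three natural
modules, three dual modules and a trivial module. This has Dynkin index
$6$, which is also the index of $J$ as a module for $I$. So the inclusion
$A_v\subseteq I$ has Rost multiplier $1$.

\begin{proposition}\label{pr:Sigma}
$\Sigma\times\bA^2$ is rational.
\end{proposition}
\begin{proof}
Let $\calC$ be the variety of the elements $s\in I$ which act on $L$ by
$a\mapsto w\sigma(a)$, for some $w\in\bT$. Over $F_s$ it contains the
cyclic permutation
\[
s_0:(\xi_i;x_i)\mapsto(\xi_{i-1};x_{i-1}),
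\]
which preserves \eqref{eq:model}. Hence $\calC$ is a torsor under
$\Sigma$. By \eqref{eq:springer}, its elements preserve the functions
$N\circ Q$ and $N$ on $V$. Consider
\[
\Omega=\{(s,v)\in\calC\times V^\circ:\ sv=v\}.
\]

By the description of the orbits, the fiber $\Omega_v$ over any
$v\in V^\circ(E)$ is nonempty, and so it is a torsor under $A_v$. As
$\Omega_v$ is contained in $I$, the induced $I$-torsor is trivial. Thus
the Rost invariant of $\Omega_v$ vanishes, and $\Omega_v\cong A_v$ by
Lemma \ref{le:A2}. This group has rank $2$, so it is rational over $E$.

Let us check next that $\Omega$ is geometrically irreducible. Over an
algebraic closure, $S$ contains the two dimensional para-Hurwitz algebra
$S_2$. As in \cite[\S 3]{E}, it has a basis $\{e^+,e^-\}$ with
\[
e^\pm*e^\pm=e^\mp,\quad e^\pm*e^\mp=0,\quad
q(e^\pm)=0,\quad q(e^+,e^-)=1.
\]
For $x=re^++r'e^-$, the vector $v_x=(x,x,x)$ is fixed by $s_0$ and
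satisfies
\[
N(Q(v_x))=(rr')^3,\qquad N(v_x)=r^3+r'^3.
\]
So any $\Sigma$-orbit in $V^\circ$ contains some $v_x$. The stabilizer of
any $v_x\in V^\circ$ is the subgroup $A_0\cong\SL_3$ of $\Aut(S)$ which
fixes $S_2$ pointwise. Hence $\Omega$ is the image of an irreducible
variety under
\[
(g,a,x)\mapsto(gas_0g^{-1},gv_x)\qquad
(g\in\Sigma,\ a\in A_0,\ v_x\in V^\circ).
\]
Taking $v$ above to be the generic point of $V$, we conclude that
$\Omega$ is rational of dimension $24+8=32$.

The fiber of $\Omega$ over $s\in\calC$ is an open subset of the space of
vectors of $V$ fixed by $s$. For $s=as_0$, this space is isomorphic to
the kernel of $a^3-1$ on $S$. As a module for $A_0$, $S$ is the sum of
$S_2$, the natural module and its dual. So this kernel is $S_2$ for a
general $a$. Therefore the general fiber of $\Omega$ over its image in
$\calC$ has dimension at most $2$. Since $\dim\calC=30$, the projection
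$\Omega\rightarrow\calC$ is dominant, and its generic fiber is open in a
vector space of dimension $2$.

Thus $\calC\times\bA^2\sim\Omega$ is rational. In particular $\calC$ has
a point over $F$, and $\calC\cong\Sigma$.
\end{proof}

\begin{remark}
The idea of multiplying by an element which induces the triality
automorphism, in order to create fixed vectors, comes from the proofs of
the Tits--Weiss conjecture in \cite{ACP1} and \cite{T3}. There it is used
to write elements of the structure group as products of $R$-trivial ones.
\end{remark}

\subsection{$\mathbf{F_4}$}\quad\null

An Albert division algebra is not known to contain a cyclic cubic
subfield in general. However, Thakur \cite{T1} proved that it always has
an isotope which contains one. This is enough for our purposes, because
Theorem \ref{th:GH} holds for any $L$.

\begin{theorem}\label{th:main}
Let $G$ be an algebraic group of type $F_4$ over a field of
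characteristic $\ne 2,3$. Then $G\times\bA^{22}$ is a rational variety.
\end{theorem}
\begin{proof}
We have $G=\Aut(J)$ for some Albert algebra $J$ \cite[\S 26]{KMRT}.
Assume first that $J$ contains a cyclic cubic \'etale subalgebra $L$, as
is the case if $J$ is reduced. By Theorem \ref{th:GH} and Proposition
\ref{pr:HS},
\[
G\times\bA^{22}\sim H\times\bA^{46}\sim\Sigma\times\bA^{44},
\]
and this is rational by Proposition \ref{pr:Sigma}.

Otherwise $J$ is a division algebra, and by \cite{T1} some isotope
$J'=J^{(x)}$ contains a cyclic cubic subfield. Let $L$ be a cubic
subfield of $J$ containing $x$. The norm of $J'$ is $N(x)N$, and its
unity is $x^{-1}\in L$. Hence $J'$ has the same group $I$ as $J$, and the
subspace $L$ is a cubic \'etale subalgebra of $J'$ too. So the pointwise
stabilizer $H$ of $L$ in $I$ is the same group for both algebras. Using
Theorem \ref{th:GH} twice,
\[
\Aut(J)\times\bA^{22}\sim H\times\bA^{46}\sim\Aut(J')\times\bA^{22},
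\]
and the last variety is rational by the first case.
\end{proof}

Both $R$-triviality and weak approximation hold for any stably rational
group. Therefore:

\begin{corollary}
Any group $G$ of type $F_4$ over $F$ is $R$-trivial. Moreover, for any
finite set of inequivalent nontrivial absolute values $v$ of $F$, the
group $G(F)$ is dense in $\prod_vG(F_v)$.
\end{corollary}

\begin{corollary}\label{co:D4}
Let $H$ be a simply connected group of type ${}^3D_4$ or ${}^6D_4$ over
$F$ with trivial Tits algebras. Then $H\times\bA^{46}$ is rational.
\end{corollary}
\begin{proof}
Such a group is the group of $L$-linear automorphisms of a twisted
composition over a cubic field $L$ \cite[\S 44]{KMRT}. By Springer's
construction \cite[\S 38]{KMRT}, it is the pointwise stabilizer of $L$ in
an Albert algebra. Now apply Theorems \ref{th:GH} and \ref{th:main}.
\end{proof}

\begin{remark}
The examples in \cite{Gi2} show that some restriction on the trialitarian
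group is needed in Corollary \ref{co:D4}. The arguments above do not
decide whether the factor $\bA^{22}$ in Theorem \ref{th:main} can be
removed, and nothing is claimed in characteristics $2$ and $3$.
\end{remark}

\end{document}
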